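# Quantum Unique Ergodicity and Random Matrix Statistics for Rough Perturbations of Spheres and Harmonic Oscillators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study quantum systems with periodic classical flow that are perturbed by a rough random potential. For $-\Delta+V$ on the round sphere $\mathbb S^d$, with $V$ an isotropic Gaussian field of regularity $s>-1$, we find a transition at $s=-1/2$. Above it, no eigenbasis is quantum ergodic. Below it, almost surely, the Liouville measure is the only semiclassical measure, both for eigenfunctions and for quasimodes up to an optimal width. On $\mathbb S^2$, where white noise is also allowed, we prove in the same regime that eigenfunctions are $O(\lambda^\epsilon)$ in sup norm, and that almost every single realization of the operator has the local spectral statistics of the Gaussian Orthogonal Ensemble (GOE). Equidistribution and GOE statistics also hold for the two-dimensional isotropic harmonic oscillator perturbed by a smooth random potential that oscillates at the scale of the wavelength.

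## 1. Introduction

### 1.1. The problem and the setting

This paper concerns the high-energy eigenfunctions of two operators. The first is the Schrödinger operator
$$P=-\Delta+V\quad\text{on the round sphere }\mathbb S^d,\qquad d\ge2 .$$
The second is the perturbed harmonic oscillator
$$\widehat P_\hbar=\widehat H_\hbar+\varepsilon_\hbar V_\hbar,\qquad \widehat H_\hbar=\tfrac12(-\hbar^2\Delta+|x|^2)\quad\text{on }L^2(\mathbb R^2).$$
In both cases the unperturbed classical flow is periodic, and the potential splits each highly degenerate eigenvalue into a cluster.

A measure $\mu$ on $S^*\mathbb S^d$ is a *semiclassical measure* of a sequence of unit vectors $\psi_j$ if, along a subsequence, $\langle\psi_j,A\psi_j\rangle\to\int\sigma(A)\,d\mu$ for every classical pseudodifferential operator $A$ of order zero. For the oscillator one tests against Weyl quantizations $\mathrm{Op}_\hbar(a)$, at energies tending to $1$. We write $\mu_L$ for the normalized Liouville measure. An operator is *quantum uniquely ergodic* if $\mu_L$ is the only semiclassical measure of its eigenfunctions.

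A unit vector $\psi$ is a *quasimode of width* $r$ if $\|(P-\lambda)\psi\|\le r$ for some real $\lambda$. As in [AM2], $\mathcal M(\widehat P_\hbar)$ and $\mathcal Q(\widehat P_\hbar,r_\hbar)$ denote the sets of semiclassical measures of eigenfunctions and of quasimodes of width $r_\hbar$.

Without a potential, every invariant probability measure is a semiclassical measure [JZ, AM1]. The basic question is which measures survive a perturbation. For a smooth perturbation the answer is governed by its average $\langle V\rangle$ along the closed orbits [We]. Macià and Rivière [MR] on Zoll manifolds, and Arnaiz and Macià [AM2] for oscillators, proved that semiclassical measures are also invariant under the Hamiltonian flow of $\langle V\rangle$. For two-dimensional periodic oscillators and $\varepsilon_\hbar=o(\hbar)$, it is shown in [AM2] that the measures of quasimodes of width $o(\varepsilon_\hbar\hbar)$ are exactly the doubly invariant measures carried by a level set of $\langle V\rangle$. A nonconstant average therefore removes some concentration, but it also prevents equidistribution. We ask whether a potential can remove all concentration.

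Random bases of spherical harmonics equidistribute and have small sup norms [Ze, VK], and quantum unique ergodicity can be produced by small nonlocal perturbations [CG]. These results do not concern Schrödinger operators. Singular perturbations of the sphere supported at points or on a geodesic have recently been studied by Verdasco [Ve1, Ve2].

For chaotic systems one expects quantum unique ergodicity [RS], sup norms of size $\lambda^\epsilon$ on surfaces [IS], and GOE statistics [BGS]. The first property is known for Hecke eigenfunctions on compact arithmetic surfaces [Li]. GOE statistics have been obtained for discrete Schrödinger operators on sequences of long boxes with vanishing noise [VV]. We know of no fixed Schrödinger operator on a closed manifold for which they had been proved. We shall see that a rough potential produces all three properties on $\mathbb S^2$.

Give $\mathbb S^d$ total volume one. Let $\Pi_\ell$ be the projector onto the space $\mathcal H_\ell$ of spherical harmonics of degree $\ell$. This space has eigenvalue $\lambda_\ell=\ell(\ell+d-1)$, dimension $N_\ell$, and a real orthonormal basis $(Y_{\ell m})$. With independent standard Gaussians $g_{\ell m}$, set
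$$V=\sum_{\ell,m}(1+\ell)^{-d/2-s}\,g_{\ell m}Y_{\ell m}. \tag{1.1}$$
Almost surely $V\in C^{s'}$ for every $s'<s$, and $V\notin H^s$. For $s>-1$, the operator $P$ is defined by its quadratic form. For $(d,s)=(2,-1)$, $V$ is white noise and $P$ is the renormalized Anderson Hamiltonian (see Appendix A). Our main assumption is
$$-1<s<-\tfrac12,\qquad\text{or}\qquad (d,s)=(2,-1). \tag{A}$$

### 1.2. Results

Define $w_k>0$ by $\mathbb E(\Pi_kV\Pi_k)^2=w_k^2\,\Pi_k$. Under (A) we have $w_k\asymp k^{-1/2-s}\to\infty$. For white noise, $w_k^2=2k+1$.

**Theorem 1.1.** *Assume* (A). *Almost surely, $P$ is quantum uniquely ergodic. More generally, $\mu_L$ is the only semiclassical measure of any sequence of unit vectors such that*
$$\|(P-\lambda)\psi_\lambda\|=o\big(\lambda^{-(1+2s)/4}\big),\qquad\lambda\to\infty .$$

This width is optimal. If $o$ is replaced by $O$, every invariant measure occurs (Remark 6.2).

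The proof also shows that the high spectrum of $P$ consists of clusters
$$\lambda_k+w_k\,x^{(k)}_i,\qquad 1\le i\le N_k,\qquad |x_i^{(k)}|\le 2+o(1).$$
To describe their fine structure, let $\varrho(E)=\frac1{2\pi}\sqrt{4-E^2}$. For $x\in\mathbb R^N$ and $F\in C_c^\infty(\mathbb R^n)$, put
$$\Phi_E(x)=\sum_{i_1,\dots,i_n\ \mathrm{distinct}}F\big(N\varrho(E)(x_{i_1}-E),\dots,N\varrho(E)(x_{i_n}-E)\big).$$
Let $p_n^{\rm GOE}$ be the limiting bulk $n$-point correlation function of the GOE at unit density. We say that a sequence of vectors $x\in\mathbb R^N$, with $N\to\infty$, has *GOE statistics* if
$$\frac1{|I|}\int_I\Phi_E(x)\,dE\longrightarrow\int_{\mathbb R^n}F\,p_n^{\rm GOE} \tag{1.2}$$
for all $n$, all $F$ and all nondegenerate compact intervals $I\subset(-2,2)$. No expectation is taken in (1.2).

**Theorem 1.2.** *Let $d=2$ and $-1\le s<-1/2$. Almost surely:*

1. *the clusters $x^{(k)}$ have GOE statistics as $k\to\infty$;*
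2. *for every $\epsilon>0$ there is $C$ such that every eigenfunction with eigenvalue $\lambda\ge1$ satisfies $\|\psi\|_{L^\infty}\le C\lambda^\epsilon\|\psi\|_{L^2}$.*

The regularity threshold cannot be raised.

**Theorem 1.3.** *Let $d\ge2$ and $s>-1/2$. Almost surely there is $f\in\mathcal H_2$ such that, for every orthonormal eigenbasis $(\psi_{k,i})$ of $P$ indexed by clusters,*
$$\liminf_{k\to\infty}\frac1{N_k}\sum_{i=1}^{N_k}\Big|\int f\,|\psi_{k,i}|^2\Big|^2>0 .$$
*In particular, no eigenbasis is quantum ergodic.*

For the oscillator, let $\hbar^{-1}\in\mathbb N$. Let $\mathcal V_\hbar\subset L^2(\mathbb R^2)$ be the space of functions $p(x)e^{-|x|^2/\hbar}$, with $p$ a real polynomial of degree at most $4/\hbar$. We take $V_\hbar$ to be $\hbar$ times a standard Gaussian vector in $\mathcal V_\hbar$. This is a smooth potential with uniformly bounded pointwise variance, and it oscillates at scale $\hbar$.

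**Theorem 1.4.** *Let $0<\varepsilon_\hbar=O(\hbar^\alpha)$ with $\alpha>1$. Almost surely, for all widths $r_\hbar=o(\varepsilon_\hbar\hbar^{1/2})$,*
$$\mathcal M(\widehat P_\hbar)=\mathcal Q(\widehat P_\hbar,r_\hbar)=\{\mu_L\}.$$
*Moreover, if the cluster at energy $1$ is written as $1+\varepsilon_\hbar\sqrt{\hbar/2\pi}\;x_i$, then $x$ has GOE statistics.*

We do not treat the endpoint $s=-1/2$, or local statistics and sup norms for $d\ge3$. The results do not address smooth chaotic systems.

The proofs rest on two observations about the compression $X$ of the potential to an eigenspace.

First, under (A), $X$ is dominated by frequencies of $V$ comparable to that of the eigenspace. The inequalities of Bandeira, Boedihardjo and van Handel [BBvH] then compare $X$ with the sum of a shift and its adjoint, in a sense strong enough to control every quasimode. Related uses of matrix concentration for the Anderson model, and of strong convergence for quantum mixing on graphs, appear in [BDH] and [BLS].

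Second, in dimension two, $X$ contains an independent GOE component of macroscopic variance. The coupling between clusters is much larger than the level spacing and depends on this same component, so it cannot be discarded. We control it by adding jumps to the random characteristics of von Soosten and Warzel [vSW]. We then apply the universality theorem of Landon, Sosoe and Yau [LSY].

### 1.3. Structure of the article

Section 2 introduces abstract hypotheses and reduces a cluster to an effective matrix. Section 3 proves equidistribution. Section 4 gives resolvent bounds almost down to the level spacing, and Section 5 derives the local statistics. Section 6 verifies the hypotheses and proves the four theorems. Appendix A constructs the operator $P$.

## 2. Quantum Averaging and the Effective Matrix

In Sections 2–5 we consider a sequence of problems indexed by $N\to\infty$. The constants $C,c>0$ do not depend on $N$.

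An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-A})$ for every $A$. We write $Y\prec Z$ if, for each $\epsilon>0$, $|Y|\le N^\epsilon Z$ w.o.p. These bounds will be uniform in the parameters, so polynomially many of them hold simultaneously. A GOE matrix $G$ is normalized by $\mathbb E(\operatorname{tr}GB)^2=\frac2N\|B\|_{\rm HS}^2$ for real symmetric $B$.

Let $H_0$ be a self-adjoint operator on a real Hilbert space, complexified when needed. Assume that its kernel has dimension $N$ and projector $\Pi$, and that the rest of its spectrum avoids $(-\Gamma,\Gamma)$, where $\Gamma\ge N^c$. Let $U$ be a centred Gaussian vector in a finite-dimensional space of bounded symmetric operators. Set
$$D=|H_0|+\Gamma,\qquad \|U\|_*=\Gamma\,\|D^{-1/2}UD^{-1/2}\|,\qquad X=\Pi U\Pi,\qquad \mathcal K(B)=\mathbb E\,XBX .$$
Diagonalizing the covariance, write $X=\sum_a\sigma_ag_aB_a$. Here $\sigma_a\ge0$, the $g_a$ are independent standard Gaussians, and $(B_a)$ is a Hilbert–Schmidt orthonormal basis of the real symmetric $N\times N$ matrices. We use the following hypotheses, with a fixed $0<c\le1$.

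- **(H1)** $\mathbb E\|U\|_*\le C(\log N)^C$.
- **(H2)** $\mathbb EX^2=I$ and $\big\|\sum_{\sigma_a>N^{-c}}\sigma_a^2B_a^2\big\|\le N^{-c}$.
- **(H3)** $\|\mathcal K^m(B)\|\le Ce^{-cm}\|B\|$ for all $m\ge0$ and all traceless Hermitian $B$.
- **(H4)** $\Gamma\ge cN^{1/2}$, and there is a linear map $\mathcal L$ from real symmetric matrices to operators such that
$$\Pi\mathcal L(B)\Pi=B,\qquad \operatorname{Cov}\mathcal L(G)\le C\operatorname{Cov}U,\qquad \|D^{-1/2}\mathcal L(B)D^{-1/2}\|_{\rm HS}\le N^{-c}\|B\|_{\rm HS}.$$

If $U'$ is centred Gaussian and $\operatorname{Cov}U'\le t\operatorname{Cov}U$, then $\sqrt t\,U$ has the law of $U'$ plus an independent centred Gaussian. Hence (H1), Jensen's inequality and Gaussian concentration give
$$\|U'\|_*\prec\sqrt t. \tag{2.1}$$

Let $\Pi^\perp=1-\Pi$. For $|E|\le3\Gamma/4$ and $\|U\|_*\le2\Gamma^{1/4}$, define
$$R=\big(\Pi^\perp(H_0+U-E)\Pi^\perp\big)^{-1}\Pi^\perp,\qquad \Omega=\Pi-RU\Pi,\qquad M(U,E)=\Pi U\Omega .$$
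For larger $\|U\|_*$, an event of negligible probability, we put $M(U,E)=\Pi U\Pi$.

**Lemma 2.1.** *Let $N$ be large, and let $\|U\|_*,\|U'\|_*\le b$ with $1\le b\le\Gamma^{1/4}$. Then*
$$\|D^{1/2}RD^{1/2}\|\le C,\quad \|D^{1/2}(\Omega-\Pi)\|\le \frac{Cb}{\Gamma^{1/2}},\quad \|M-X\|\le \frac{Cb^2}{\Gamma},\quad\|\partial_EM\|\le \frac{Cb^2}{\Gamma^{2}}. \tag{2.2}$$
*Moreover, the following hold.*

1. *$H_0+U$ has exactly $N$ eigenvalues $x_1\le\dots\le x_N$ in $[-3\Gamma/4,3\Gamma/4]$. If $\mu_i(E)$ are the ordered eigenvalues of $M(U,E)$, then $|x_i-\mu_i(E)|\le Cb^2\Gamma^{-2}|x_i-E|$.*
2. *If $(H_0+U-E)\psi=r$, then $\psi=\Omega\Pi\psi+Rr$ and $(M-E)\Pi\psi=\Omega^*r$.*
3. *$\|M(U+U',E)-M(U,E)-\Omega^*U'\Omega\|\le C\|U'\|_*^2/\Gamma$. Also, both in operator norm and in Hilbert–Schmidt norm,*
$$\|\Omega^*U'\Omega-\Pi U'\Pi\|\le Cb\,\|D^{-1/2}U'D^{-1/2}\| .$$

*Proof.* On the range of $\Pi^\perp$ we have $|H_0-E|\ge D/8$, so a Neumann series gives the bound on $R$. The other bounds in (2.2) follow from $\|D^{-1/2}U\Pi\|\le b\Gamma^{-1/2}$ and $\partial_EM=-(\Omega-\Pi)^*(\Omega-\Pi)$.

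Write vectors as $\Omega u+u'$, with $u=\Pi u$ and $u'=\Pi^\perp u'$. In these coordinates the quadratic form of $H_0+U-E$ is block diagonal, with blocks $M-E$ and $R^{-1}$. This gives (2). It also shows that the eigenvalues, with multiplicity, are the solutions of $\mu_i(E)=E$. Each $\mu_i$ is $O(b)$ and has Lipschitz constant $Cb^2\Gamma^{-2}<1$, which proves (1).

Adding $U'$ and taking the Schur complement in the same coordinates gives
$$M(U+U',E)=M(U,E)+\Omega^*U'\Omega-\Omega^*U'R_{U+U'}U'\Omega .$$
Since $\|D^{1/2}\Omega\|\le C\Gamma^{1/2}$, statement (3) follows from (2.2). ∎

## 3. Free Probability and Equidistribution

We use two results from [BBvH, §2]. Let $Y=A_0+\sum g_aA_a$, with deterministic Hermitian $n\times n$ coefficients. Let $\sigma^2=\|\sum_{a\ne0} A_a^2\|$, and let $v^2$ be the norm of the covariance of $Y$ for the Hilbert–Schmidt inner product. With $l_a$ the left creation operators on full Fock space, put
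$$Y_{\rm free}=A_0\otimes1+\sum_{a\neq0} A_a\otimes(l_a+l_a^*).$$

- **(F1)** With probability at least $1-e^{-u^2}$, the spectrum of $Y$ lies within $C\big(\sqrt{v\sigma}\,(\log n)^{3/4}+vu\big)$ of the spectrum of $Y_{\rm free}$.
- **(F2)** The expected normalized trace of $(Y-z)^{-1}$ differs by at most $Cv^2\sigma^2(\operatorname{Im}z)^{-5}$ from that of $(Y_{\rm free}-z)^{-1}$, taken in the vacuum state.

We call a random matrix *semicircular of variance $\tau$* if, w.o.p., its empirical spectral law is within $o(1)$ of the semicircle law of variance $\tau$, and its spectrum is within $o(1)$ of $[-2\sqrt\tau,2\sqrt\tau]$.

**Lemma 3.1.** *Under* (H2), *$X$ is semicircular of variance $1$.*

*Proof.* Let $X'$ be the part of $X$ with $\sigma_a\le N^{-c}$. The matrix Khintchine inequality
$$\mathbb E\Big\|\sum g_aA_a\Big\|\le\sqrt{2\log(2n)}\,\Big\|\sum A_a^2\Big\|^{1/2} \tag{3.1}$$
and Gaussian concentration give $\|X-X'\|\prec N^{-c/2}$.

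Write $X'_{\rm free}=S_0+S_0^*$, where $S_0=\sum_{\sigma_a\le N^{-c}}\sigma_aB_a\otimes l_a$. We identify $B$ with $B\otimes1$. Since $l_a^*l_b=\delta_{ab}$, we have $S_0^*BS_0=\mathbb EX'BX'$. By (H2), this differs from $\mathcal K(B)$ by at most $N^{-c}\|B\|$. Thus $S=S_0(\mathbb EX'^2)^{-1/2}$ is an isometry, and with $J=S+S^*$,
$$\|J-X'_{\rm free}\|\le CN^{-c},\qquad\|S^*BS-\mathcal K(B)\|\le CN^{-c}\|B\|. \tag{3.2}$$

The isometry $S$ raises the Fock degree, so it is a direct sum of unilateral shifts. The kernel of $S^*$ contains the vacuum sector. Hence $J$ has spectrum $[-2,2]$, and its spectral measure in any unit vector of that sector is the semicircle law.

Now apply (F1) with $u=N^{c/2}$, and (F2). The normalized trace of $(X'-z)^{-1}$ is $N^{-c}(\operatorname{Im}z)^{-2}$-Lipschitz in $(g_a)$, so it concentrates around its mean. ∎

**Proposition 3.2.** *Assume* (H2) *and* (H3). *Let $B$ be a deterministic traceless Hermitian matrix with $\|B\|\le1$. W.o.p., for all $E\in\mathbb R$ and all unit vectors $u\in\mathbb C^N$,*
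$$|\langle u,Bu\rangle|\le C\big(N^{-c/200}+\|(X-E)u\|^{1/10}\big).$$

*Proof.* By Lemma 3.1 we may assume $|E|\le4$. Fix $N^{-c/40}\le\eta\le1/2$.

*Step 1: the free model.* Let $Q_m=1-S^mS^{*m}$. For a unit vector $f$, (3.2) and (H3) give
$$|\langle f,Bf\rangle|\le\|S^{*m}BS^m\|+2\|Q_mf\|\le Ce^{-cm}+CmN^{-c}+2\|Q_mf\|.$$
On each shift, the sine transform turns $J$ into multiplication by $2\cos\theta$ on $L^2(0,\pi)$. It turns $Q_m$ into the projector onto the span of $\sin\theta,\dots,\sin m\theta$. The set where $|2\cos\theta-E|\le\eta$ has length $O(\sqrt\eta)$, so
$$\|Q_mf\|\le C\sqrt m\,\eta^{1/4}+\eta^{-1}\|(J-E)f\| .$$
Take $m$ to be a large multiple of $|\log\eta|$. Using $2y/\eta\le\eta+y^2/\eta^3$ and (3.2), we obtain the operator inequality
$$\beta B\le C_0\eta^{1/5}+2\eta^{-3}(X'_{\rm free}-E)^2,\qquad -1\le\beta\le1. \tag{3.3}$$

*Step 2: transfer to $X'$.* Consider the Gaussian matrix
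$$Y_{\beta,E}=\begin{pmatrix}2C_0\eta^{1/5}-\beta B&X'-E\\ X'-E&-\eta^3/2\end{pmatrix}.$$
Its Schur complement is
$$Z_{\beta,E}=2C_0\eta^{1/5}-\beta B+2\eta^{-3}(X'-E)^2 .$$
By (3.3), the free version of $Z_{\beta,E}$ is at least $C_0\eta^{1/5}$. Block factorization shows that the free version of $Y_{\beta,E}$ has an inverse of norm at most $C\eta^{-9}$.

Since $\eta^9\gg N^{-c/3}$, (F1) gives the same bound for $Y_{\beta,E}^{-1}$ w.o.p., with a larger constant. A net of mesh $1/N$ extends this to all $|\beta|\le1$ and $|E|\le4$. Hence $Z_{\beta,E}$ is always invertible. It is positive at $\beta=0$, and therefore at $\beta=\pm1$. This proves
$$|\langle u,Bu\rangle|\le2C_0\eta^{1/5}+2\eta^{-3}\|(X'-E)u\|^2 .$$

This bound holds simultaneously for all dyadic $\eta$ in our range. Use $\|X-X'\|\prec N^{-c/2}$, and choose $\eta$ comparable to $\max\big(\|(X-E)u\|^{1/2},N^{-c/40}\big)$. ∎

## 4. Propagation of Resolvents by Matrix Brownian Motion

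Write $z=E+i\eta$ and $m_M(z)=N^{-1}\operatorname{tr}(M-z)^{-1}$. Let $m_{\rm sc}(z)$ be the root of $m^2+zm+1=0$ with positive imaginary part.

We call a random real symmetric matrix $M$ *regular* if, for every $\delta>0$ and every deterministic real unit vector $v$, the following hold w.o.p., uniformly in $N^{-1+\delta}\le\eta\le1$:
$$\|M\|\le5,\qquad \oper{Im}m_M(z)+\operatorname{Im}\langle v,(M-z)^{-1}v\rangle\le C\quad\text{for }|E|\le10, \tag{4.1}$$
$$m_M(z)=m_{\rm sc}(z)+o(1)\quad\text{for }E\text{ in any fixed compact subset of }(-2,2). \tag{4.2}$$
In particular, the number of eigenvalues in any interval of length $\eta\ge1/N$ is $\prec N\eta$.

Let $W_t$ be a matrix Brownian motion for a filtration $(\mathcal F_t)$, with $W_1$ a GOE matrix.

**Proposition 4.1.** *Let $T_N\to T\in(0,1/2)$, and let $A$ be $\mathcal F_0$-measurable and semicircular of variance $1-T$. Suppose that*
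$$M_t=A+W_t+\sum_{t_j\le t}\Xi_j,\qquad \|\Xi_j\|\prec\sqrt{(T_N-t_j)/N}+1/N .$$
*Here the $t_j\in(0,T_N]$ are $O(\log N)$ deterministic times, and $\Xi_j$ is real symmetric and $\mathcal F_{t_j}$-measurable. Then $M=M_{T_N}$ is regular.*

*Proof.* The norm bound follows from Lemma 3.1 applied to $W_{T_N}$. Put $K=N^{\delta/2}$. We claim that w.o.p., whenever
$$|E|\le10,\qquad K/N\le\eta\le1,\qquad N\eta\operatorname{Im}m_M(z)\ge K, \tag{4.3}$$
the number $m=m_M(z)$ satisfies
$$m^2+zm+1=o(1),\qquad \operatorname{Im}\langle v,(M-z)^{-1}v\rangle\le C\operatorname{Im}m. \tag{4.4}$$

*Step 1: characteristics.* Consider solutions of $\dot z_t=-m_{M_t}(z_t)$, stopped when $\eta_t=\operatorname{Im}z_t$ reaches $1/(2N)$. Put
$$R_t=(M_t-z_t)^{-1},\qquad m_t=N^{-1}\operatorname{tr}R_t,\qquad\rho_t=\operatorname{Im}m_t=-\dot\eta_t,$$
and $q_t=\operatorname{Im}\langle v,R_tv\rangle=\eta_t\|R_tv\|^2$.

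Between jumps, Itô's formula gives
$$dR_t=-R_t\,dW_t\,R_t+N^{-1}R_t^3\,dt .$$
The drift of $m_t$ is therefore at most $\rho_t/(N\eta_t^2)$, and its quadratic variation grows at rate at most $2\rho_t/(N^2\eta_t^3)$. Since $\rho_t=-\dot\eta_t$, these integrate to at most $(N\eta_t)^{-1}$ and $(N\eta_t)^{-2}$. Similarly, the total drift and the quadratic variation of $\log q_t$ are at most $2\Theta_t$, where
$$\Theta_t=\int_0^t\frac{du}{N\eta_u^2}.$$

Apply the exponential martingale inequality, stopping at dyadic values of $\eta_t$. W.o.p., for all $t$:

- the continuous part of $m_t-m_0$ is $O\big(K^{1/4}/(N\eta_t)\big)$;
- if $\Theta_t\le4/K$, the continuous part of $\log q_t-\log q_0$ is $O(K^{-1/4})$.

We impose both bounds for all starting points in a deterministic $N^{-20}$-net of $\{|z|\le N\}$.

This net is sufficient. Given $z$ as in (4.3), solve the equation backwards from $z_{T_N}=z$. The bounds $|m_t|\le1/\eta_t$ give $|z_0|\le N$ and $\eta_0\le2$. For two characteristics, Cauchy–Schwarz gives
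$$|m_t-m_t'|\le\tfrac12|z_t-z_t'|\,(\rho_t/\eta_t+\rho'_t/\eta'_t),$$
so $|z_t-z_t'|\sqrt{\eta_t\eta_t'}$ is nonincreasing. Hence some characteristic from the net ends within $N^{-18}$ of $z$. It suffices to prove (4.4) at its endpoint, which we again call $z$. There $\eta\ge K/(2N)$ and $N\eta\rho\ge K/2$, where $\rho=\operatorname{Im}m$.

*Step 2: jumps.* Suppose that $\rho/2\le\rho_u\le2\rho$ on $[t,T_N]$. On this interval,
$$\eta_u\ge\eta+\tfrac12\rho\,(T_N-u)\ge\max\Big(\frac K{2N},\sqrt{\frac{K(T_N-u)}N}\Big).$$
Each jump in $[t,T_N]$ therefore has norm $O(K^{-1/4}\eta_{t_j})$. By the resolvent identity, it multiplies $q$ by $1+O(K^{-1/4})$ and changes $m_u$ by $O(K^{-1/4}\rho)$.

There are $O(\log N)$ jumps, and the continuous variation of $m_u$ is $O(K^{-3/4}\rho)$. The assumption on $\rho_u$ thus propagates backwards to time zero, with $m_u=m+o(\rho)$ throughout. It follows that $\Theta_{T_N}\le2/(N\eta\rho)\le4/K$. Consequently,
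$$m_A(z_0)=m+o(\rho),\qquad z_0=z+T_Nm+o(\rho),\qquad q_{T_N}=(1+o(1))\,q_0. \tag{4.5}$$

*Step 3: the initial point.* Taking imaginary parts in (4.5) gives
$$N^{-1}\operatorname{tr}|A-z_0|^{-2}=\rho_0/\eta_0\le2/T. \tag{4.6}$$
By Cauchy–Schwarz, $m_A(z_0)$ is bounded, and hence so are $m$ and $z_0$.

Let $\nu$ be the semicircle law of variance $1-T$. For small $r$, uniformly in $x_0\in\operatorname{supp}\nu$,
$$\int\frac{d\nu(x)}{(x-x_0)^2+r^2}\ge cr^{-1/2}.$$
Comparing with (4.6) for a small fixed $r$, we see that $z_0$ stays at a fixed positive distance from $\operatorname{supp}\nu$. It therefore stays away from the spectrum of $A$. Hence $q_0\le C\eta_0\le C'\rho_0$, and $(1-T)m^2+z_0m+1=o(1)$. With (4.5), this proves (4.4).

*Step 4: conclusion.* The claim gives (4.1) wherever (4.3) holds. Suppose instead that $\eta\ge K/N$ and $N\eta\operatorname{Im}m<K$. Then $\operatorname{Im}m\le1$. Increase $\eta$ to a value $\eta'\le1$ where $N\eta'\operatorname{Im}m=K$. The function $\eta\operatorname{Im}\langle v,(M-z)^{-1}v\rangle$ is increasing in $\eta$, and at $\eta'$ it is at most $CK/N$ by (4.4). This proves (4.1).

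For $E$ in a compact subset of $(-2,2)$, (4.4) forces $m=m_{\rm sc}+o(1)$, so $\operatorname{Im}m\ge c$. By continuity, condition (4.3) propagates from $\eta=1$ down to $\eta=K^2/N$. This proves (4.2). ∎

Now assume (H1), (H2) and (H4). Fix $T\in(0,1/2)$ such that $T\operatorname{Cov}\mathcal L(G)\le\operatorname{Cov}U$. We may realize $U$ as the endpoint of
$$U_t=U_0+\mathcal L(W_t),\qquad 0\le t\le T, \tag{4.7}$$
where $U_0$ is centred Gaussian and independent of $W$.

**Corollary 4.2.** *Let $|E_0|\le3$, $T\ge T_N\to T$ and $0\le t'=o(1)$. If $G_1$ is an independent GOE matrix, then $M(U_{T_N},E_0)+\sqrt{t'}\,G_1$ is regular.*

*Proof.* The covariance of $\Pi U_0\Pi$ has eigenvectors $B_a$ and eigenvalues $\sigma_a^2-2T/N$. Its expected square is $(1-T-T/N)I$. By Lemma 3.1 and (2.2), $A=M(U_0,E_0)$ is semicircular of variance $1-T$.

Use the times $t_j=T_N(1-2^{-j})$ with $2^j\le N$, followed by $T_N$. Define
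$$\Xi_j=M(U_{t_j},E_0)-M(U_{t_{j-1}},E_0)-(W_{t_j}-W_{t_{j-1}}).$$
By (2.1), Lemma 2.1(3) and $\Gamma\ge cN^{1/2}$,
$$\|\Xi_j\|\prec\Gamma^{-1}\sqrt{t_j-t_{j-1}}\prec\sqrt{(T_N-t_j)/N}+1/N .$$
Continue the Brownian motion without jumps for a further time $t'$, and apply Proposition 4.1. ∎

## 5. Local Statistics of a Cluster

We use the following theorem [LSY, Theorem 2.2].

**Fixed energy universality.** *Let $\sigma>0$, and suppose that $g\ge N^{-1+\sigma}$, $h\le N^{-\sigma}$ and $gN^\sigma\le t\le h^2N^{-\sigma}$. Let $A$ be deterministic and real symmetric, with $\|A\|\le C$ and*
$$c\le\operatorname{Im}m_A(E+i\eta)\le C\qquad\text{for }|E-E_0|\le h,\quad g\le\eta\le10 .$$
*Let $\varrho_t$ be the density of the free convolution of its empirical law with the semicircle law of variance $t$. Then the eigenvalues $y_i$ of $A+\sqrt t\,G$ satisfy, uniformly in such $A$ and in $|E-E_0|\le h/2$,*
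$$\mathbb E\sum_{i_1,\dots,i_n\ \mathrm{distinct}}F\big(N\varrho_t(E)(y_{i_1}-E),\dots,N\varrho_t(E)(y_{i_n}-E)\big)\to\int F\,p_n^{\rm GOE}.$$

**Proposition 5.1.** *Assume* (H1), (H2) *and* (H4), *and let $x$ be the cluster of Lemma 2.1. For fixed $F$ and $I$, w.o.p.,*
$$\frac1{|I|}\int_I\Phi_E(x')\,dE=\int F\,p_n^{\rm GOE}+o(1)$$
*for all $x'$ with $\max_i|x_i'-x_i|\le N^{-2}$.*

*Proof.* Put $h=N^{-1/10}$, and divide $I$ into intervals of length between $h/2$ and $h$. By a union bound it suffices to treat one such interval $I_0$, with centre $E_0$. Set
$$\gamma=N^{-c/2},\qquad\delta=\min(c/4,1/10),\qquad t=N^{-1+\delta}.$$

*Step 1: linearization.* By (4.7), $U=U_{T-t}+\sqrt t\,\mathcal L(G)$ with $G$ independent of $U_{T-t}$. Let $M_0$ and $\Omega_0$ be the operators attached to $(U_{T-t},E_0)$, and put $\mathcal T(B)=\Omega_0^*\mathcal L(B)\Omega_0$. Lemma 2.1(3) and (H4) give
$$\|M(U,E_0)-M_0-\sqrt t\,\mathcal T(G)\|\prec t/\Gamma,\qquad \|\mathcal T-\mathrm{Id}\|_{\rm HS\to HS}\le\gamma\ \text{ w.o.p.} \tag{5.1}$$
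On the exceptional event we redefine $\mathcal T=\mathrm{Id}$.

Conditionally on $U_{T-t}$, the covariance of $\mathcal T(G)$ lies between $(1-\gamma)^2\frac2N$ and $(1+\gamma)^2\frac2N$. After enlarging the probability space, we can therefore write
$$\mathcal T(G)=(1-\gamma)G_1+G_2 .$$
Conditionally, the two terms are independent, $G_1$ is GOE, and $G_2$ is centred Gaussian with covariance at most $8\gamma/N$. Set
$$t'=t(1-\gamma)^2,\qquad M_1=M_0+\sqrt{t'}\,G_1,\qquad Y=\sqrt t\,G_2 .$$
By Corollary 4.2, both $M_0$ and $M_1$ are regular. Let $y_1\le\dots\le y_N$ be the eigenvalues of $M_1$.

*Step 2: removal of $Y$.* Fix $i$ and put $Q=|M_1-y_i|+1/N$. Regularity gives $\operatorname{tr}Q^{-1}\prec N$. Condition on $U_{T-t}$ and $G_1$. In an eigenbasis of $M_1$, the entries of $Y$ are then centred Gaussians of variance at most $8t\gamma/N$. Hence
$$\kappa^2:=\|Q^{-1/2}YQ^{-1/2}\|_{\rm HS}^2\prec\frac{t\gamma}N(\operatorname{tr}Q^{-1})^2\prec N^{-c/4}.$$

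We have $M_1-\kappa Q\le M_1+Y\le M_1+\kappa Q$. For $\kappa<1$, the functions $y\mapsto y\pm\kappa(|y-y_i|+1/N)$ are increasing. By the min-max principle, the $i$-th eigenvalue of $M_1+Y$ is within $\kappa/N$ of $y_i$.

Combine this with (5.1) and Lemma 2.1(1). For some $c'>0$, we get $|x_i'-y_i|\prec N^{-1-c'}$ whenever one of these two numbers is within $h$ of $E_0$. For each $E$, the number of indices contributing to $\Phi_E$ is $\prec1$. Therefore
$$\sup_{E\in I_0}|\Phi_E(x')-\Phi_E(y)|\prec N^{-c'}. \tag{5.2}$$

*Step 3: the conditional mean.* W.o.p., fixed energy universality applies to $A=M_0$, with time $t'$ and $g=N^{-1+\delta/2}$.

We check the density. The Stieltjes transform of the free convolution at $z$ is $m_{M_0}(\omega)$, where $\omega$ is the unique solution in the upper half-plane of $\omega=z+t'm_{M_0}(\omega)$. Fix a small $\epsilon>0$, and let $\operatorname{Im}z$ be small. By (4.2), the map $\omega\mapsto z+t'm_{M_0}(\omega)$ sends the closed disc of radius $\epsilon t'$ about $z+t'm_{\rm sc}(E)$ into itself. Its fixed point lies in this disc, so $\varrho_{t'}(E)=\varrho(E)+o(1)$.

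Dilating $F$ by a factor $1+o(1)$ changes it by at most $o(1)$ times a fixed nonnegative test function. Thus, w.o.p. and uniformly for $E\in I_0$,
$$\mathbb E[\Phi_E(y)\mid M_0]=\int F\,p_n^{\rm GOE}+o(1). \tag{5.3}$$

*Step 4: concentration.* Let $\phi\in C_c^\infty(\mathbb R;[0,1])$ equal $1$ on a large interval depending on $F$ and $I$. For a small $\epsilon>0$, define
$$\Psi(y)=\frac1{|I_0|}\int_{I_0}\Phi_E(y)\ \phi\Big(N^{-\epsilon}\sum_i\phi\big(N(y_i-E)\big)\Big)\,dE .$$
By regularity of $M_1$, the cutoff equals $1$ for all $E$ w.o.p. Since $|\Phi_E|\le CN^n$, it has a negligible effect on the conditional mean.

For all $y\in\mathbb R^N$, the derivative of the integrand in $y_i$ is $O(N^{1+n\epsilon})$. It vanishes unless $|y_i-E|\le C/N$. So $\Psi$ is Lipschitz for the Euclidean norm, with constant $CN^{1/2+n\epsilon}/h$.

By the Hoffman–Wielandt inequality, $\Psi(y)$ is then a Lipschitz function of the standard Gaussian coordinates of $G_1$, with constant
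$$C\sqrt t\,N^{n\epsilon}/h\le CN^{-1/4}.$$
Gaussian concentration gives $|\Psi-\mathbb E[\Psi\mid M_0]|\prec N^{-1/4}$. With (5.2) and (5.3), this proves the proposition. ∎

## 6. Proofs of Theorems 1.1–1.4

### 6.1. The hypotheses on the sphere

The kernel of $\Pi_\ell$ is $N_\ell\,p_\ell(\theta)$, where $\theta$ is the geodesic distance and $p_\ell(0)=1$. We use the classical estimates for Gegenbauer polynomials [Sz, Chapters 7–8]:
$$|p_\ell(\theta)|\le C(1+\ell\sin\theta)^{-(d-1)/2}, \tag{6.1}$$
$$\sqrt{N_k}\,p_k(\theta)=c_d(\sin\theta)^{-(d-1)/2}\cos\Big(\big(k+\tfrac{d-1}2\big)\theta-\tfrac{(d-1)\pi}4\Big)+o(1). \tag{6.2}$$
The second holds locally uniformly in $(0,\pi)$.

Let $a(i,j,\ell)=\int_{\mathbb S^d}p_ip_jp_\ell$. By rotation invariance, the nonnegative operator $\sum_mY_{\ell m}\Pi_iY_{\ell m}$ acts on $\mathcal H_j$ as the scalar $N_iN_\ell\,a(i,j,\ell)$. Thus $a\ge0$. Moreover $\sum_\ell N_\ell\,a(i,j,\ell)=1$, and $a(i,j,\ell)=0$ unless $|i-j|\le\ell\le i+j$.

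Let $h_\tau(\theta)$ be the heat kernel. Its Gaussian upper bound and (6.1) give, for $\mu\ge1$,
$$\sum_{\ell\le\mu}N_\ell\,a(i,j,\ell)\le C\int_{\mathbb S^d}h_{\mu^{-2}}\,p_ip_j\le\frac{C}{\sqrt{N_iN_j}}\int_0^\pi h_{\mu^{-2}}\,d\theta\le\frac{C\mu^{d-1}}{\sqrt{N_iN_j}}. \tag{6.3}$$

Put $\kappa_\ell=(1+\ell)^{-d-2s}$, which is nonincreasing. Under (A),
$$\sum_\ell\kappa_\ell N_\ell\,a(i,j,\ell)\le C\kappa_{\max(i,j)}. \tag{6.4}$$
Indeed, if $i$ and $j$ are within a factor $2$, this follows by summing (6.3) dyadically, since $-1-2s>0$. Otherwise only degrees $\ell\asymp\max(i,j)$ occur.

Now write $N=N_k$, $\Pi=\Pi_k$ and $w=w_k$. Since $w^2=N\sum_\ell\kappa_\ell N_\ell\,a(k,k,\ell)$, we have
$$N\kappa_{2k}\le w^2\le CN\kappa_{2k}. \tag{6.5}$$
By the Funk–Hecke formula and (6.1), the matrices $\Pi Y_{\ell m}\Pi$ are mutually orthogonal, and
$$\|\Pi Y_{\ell m}\Pi\|_{\rm HS}^2=N\tau_\ell,\qquad \tau_\ell=Na(k,k,\ell)\le C\int_0^\pi|p_\ell|\,d\theta\le C(1+\ell)^{-1/2}. \tag{6.6}$$

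Let $L$ be a power of two comparable to $k^{A}$, where $A$ is a large fixed number. Let $V_{\le L}$ be the sum (1.1) restricted to $\ell\le L$. Set
$$H_0=(-\Delta-\lambda_k)/w,\qquad U=V_{\le L}/w,\qquad\Gamma=2k/w\ge ck^{1/2}.$$
On $\mathcal H_j$, the operator $D$ equals $D_j/w$, where $D_j=|\lambda_j-\lambda_k|+2k$.

**Lemma 6.1.** *Under* (A), *hypotheses* (H1)–(H3) *hold. If $d=2$, then* (H4) *holds as well.*

*Proof.* (H1). Let $Z=D^{-1/2}UD^{-1/2}$, and let $Q$ project onto degrees at most $L'$, a sufficiently large power of $k$. Since $\mathbb E\|V_{\le L}\|_\infty$ is polynomially bounded, $\mathbb E\|Z-QZQ\|\le k^{-1}$. By (6.4) and $s\ge-1$,
$$\|\mathbb E(QZQ)^2\|\le\frac Ck\sum_{i\le L'}\frac{N_i\kappa_i}{D_i}\le\frac{Cw^2\log k}{k^2}.$$
Now apply (3.1).

(H2). The identity $\mathbb EX^2=I$ is the definition of $w$. The nonzero covariance eigenvalues are $\kappa_\ell N\tau_\ell/w^2$. Let $\mu=k^{1-1/(8d)}$. For $\ell\ge\mu$, (6.5) and (6.6) bound these eigenvalues by
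$$C(k/\mu)^d\mu^{-1/2}\le Ck^{-1/4}.$$
By (6.3), the degrees $\ell<\mu$ contribute $O\big((\mu/k)^{-1-2s}\big)$ to $\mathbb EX^2$.

(H3). For a Hermitian operator $B$ on $\mathcal H_k$, put $b(x)=B(x,x)/N$ and $\mathcal K_0(B)=\Pi b\Pi$. Completeness of the spherical harmonics gives
$$\sum_{\ell\le2k,\,m}\Pi Y_{\ell m}BY_{\ell m}\Pi=N\mathcal K_0(B).$$
Hence $\mathcal K=\alpha\mathcal K_0+(1-\alpha)\mathcal K_1$, where $\alpha=N\kappa_{2k}/w^2\ge c$ and both maps are positive and unital. Such maps do not increase $\operatorname{osc}B=\lambda_{\max}(B)-\lambda_{\min}(B)$.

We have $\mathcal K_0^2(B)=\Pi b'\Pi$, where $b'$ is the image of $b$ under the Markov kernel $Np_k^2$. By (6.2), each row of this kernel is bounded below by a fixed positive constant on a set of volume at least $2/3$. Any two rows therefore have a common part of fixed positive mass. It follows that
$$\operatorname{osc}\mathcal K_0^2(B)\le\operatorname{osc}b'\le(1-c')\operatorname{osc}b\le(1-c')\operatorname{osc}B .$$
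So $\mathcal K^2$ contracts oscillation by the factor $1-\alpha^2c'$. Since $\mathcal K$ preserves the trace, (H3) follows.

(H4). Let $d=2$ and $b_j=4^{-j}\binom{2j}j\asymp(1+j)^{-1/2}$. Adams's formula for products of Legendre polynomials [AAR, §6.8] gives, for $0\le j\le k$,
$$\tau_{2j}=\frac{2k+1}{2k+2j+1}\,\frac{b_j^2\,b_{k-j}}{b_{k+j}}\ge\frac c{1+j}. \tag{6.7}$$
The space $\bigoplus_{j\le k}\mathcal H_{2j}$ has dimension $N(N+1)/2$. By (6.6) and (6.7), $f\mapsto\Pi f\Pi$ maps it bijectively onto the real symmetric matrices. Let $\mathcal L$ be the inverse map.

We have $\|\mathcal L(B)\|_{L^2}\le C\|B\|_{\rm HS}$, so $\mathcal L(G)$ has $L^2$ covariance at most $C/N$. On degrees at most $2k$, the covariance of $U$ is at least $\kappa_{2k}/w^2\ge c/N$. This gives the covariance condition.

Finally, (6.1) gives
$$|D^{-1}(x,y)|\le\frac{Cw}{\sqrt{\sin\theta}}\sum_j\frac{\sqrt{1+j}}{D_j}\le\frac{Cw\log k}{\sqrt{k\sin\theta}} .$$
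Since $w^2\le Ck$, for even $\ell\le2k$ we obtain
$$\|D^{-1/2}Y_{\ell m}D^{-1/2}\|_{\rm HS}^2=\int D^{-1}(x,y)^2p_\ell\,dy\le\frac{C\log^2k}{\sqrt{1+\ell}}\le\frac{C\log^2k}{\sqrt k}\,N\tau_\ell .$$
Both quadratic forms in the last inequality of (H4) are diagonal in the basis $(Y_{\ell m})$, so that inequality follows. ∎

### 6.2. Proofs of Theorems 1.1, 1.2 and 1.3

By Lemma A.1, $P$ is approximated by
$$P_L=-\Delta+V_{\le L}+c_L=\lambda_k+c_L+w(H_0+U),\qquad c_L=O(\log k).$$
Let $\psi$ be a unit vector with $\|(P-\lambda)\psi\|\le Cw$, where $\lambda$ is large and $\lambda_k$ is the nearest unperturbed eigenvalue. With $\Lambda$ as in Lemma A.1, put $\tilde\psi=(P_L+\Lambda)^{-1}(P+\Lambda)\psi$. Then
$$\|\tilde\psi-\psi\|+\|(P_L-\lambda)\tilde\psi-(P-\lambda)\psi\|\le k^{-A'}, \tag{6.8}$$
where $A'$ can be made as large as we wish by increasing $A$. By the min-max principle, the eigenvalues of size $O(k^2)$ of $P$ and $P_L$ also agree within $k^{-A'}$.

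By the Borel–Cantelli lemma, each estimate that holds w.o.p. holds almost surely for large $k$. Lemmas 2.1 and 3.1 now give the description of the clusters in Section 1.2.

*Proof of Theorem 1.1.* Let $r=\|(P-\lambda)\psi\|/w\le1$ and $E=(\lambda-\lambda_k-c_L)/w$. Then $|E|\le3\Gamma/4$. By (6.8) and Lemma 2.1(2),
$$\|\psi-\Pi\tilde\psi\|\le k^{-1/3},\qquad\|(X-E)\Pi\tilde\psi\|\le2r+k^{-1/3}.$$

Let $\mathsf A$ be a self-adjoint classical pseudodifferential operator of order zero. The group $SO(d+1)$ is transitive on $S^*\mathbb S^d$. So the average of $\mathsf A$ over rotations equals $\int\sigma(\mathsf A)\,d\mu_L$ plus an operator of order $-1$. Therefore
$$N^{-1}\operatorname{tr}(\Pi\mathsf A)=\int\sigma(\mathsf A)\,d\mu_L+O(1/k).$$
Proposition 3.2, applied to the traceless part of $\Pi\mathsf A\Pi$, gives
$$\Big|\langle\psi,\mathsf A\psi\rangle-\int\sigma(\mathsf A)\,d\mu_L\Big|\le C\big(k^{-c'}+r^{1/10}\big).$$

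Apply this to countably many operators whose principal symbols are dense. Compact errors do not matter, because the quasimodes tend weakly to zero. Since $w\asymp\lambda^{-(1+2s)/4}$, the theorem follows. ∎

**Remark 6.2.** For any unit vector $u\in\mathcal H_k$, we have at $E=0$ that $(H_0+U)\Omega u=Mu$ and $\Omega u=u+o(1)$. Transferring from $P_L$ to $P$ as in (6.8) gives a quasimode of width $O(w)$ that is asymptotic to $u$. By [JZ], every invariant probability measure occurs at this width.

*Proof of Theorem 1.2.* For (1), apply Proposition 5.1 to countably many $F$ and $I$. Approximation from above and below gives (1.2) for all $F$ and $I$. The same approximation and the continuity of $\varrho$ show that the common shift $c_L/w=o(1)$ does not affect (1.2).

For (2), let $\psi$ be a normalized eigenfunction, and put $u=\Pi\tilde\psi$ and $M=M(U,0)$. Here $|E|\le3$. Lemma 2.1 gives $\|(M-E)u\|\prec\Gamma^{-2}+k^{-A'}\prec1/N$. The matrix $M$ is regular by Corollary 4.2.

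Take $\eta=N^{-1+\delta}$ and the unit vector $v_x=N^{-1/2}\Pi(x,\cdot)$. Cauchy–Schwarz and (4.1) yield
$$|u(x)|^2=N|\langle v_x,u\rangle|^2\le N\,\|(M-E-i\eta)^{-1}v_x\|^2\,\|(M-E+i\eta)u\|^2\le CN\eta=CN^\delta .$$
This holds simultaneously on a $k^{-2}$-net. Since $\|\nabla u\|_\infty\le Ck^{3/2}$, it holds everywhere.

It remains to bound $\psi-u$. By Lemma A.1, $\|\psi\|_{C^\gamma}\le C\lambda^2$. Choose $\tau$ to be a negative power of $k$ such that $\|\psi-e^{\tau\Delta}\psi\|_\infty\le1$. For $A'$ large, (6.8) gives $\|e^{\tau\Delta}(\psi-\tilde\psi)\|_\infty\le1$.

Lemma 2.1 gives $\|D^{1/2}\Pi^\perp\tilde\psi\|\prec\Gamma^{-1/2}$. Hence, by Cauchy–Schwarz,
$$\|e^{\tau\Delta}\Pi^\perp\tilde\psi\|_\infty^2\prec\frac w\Gamma\sum_j\frac{N_je^{-2\tau\lambda_j}}{D_j}\le C\log k .$$
Finally $\|e^{\tau\Delta}u\|_\infty\le\|u\|_\infty$, and $\delta>0$ is arbitrary. ∎

*Proof of Theorem 1.3.* The covariance of $V$ is dominated by the one for $s=-3/5$. So (H1) holds with $w$ replaced by $k^{1/10}$. Lemma 2.1 and (6.8) then show that the $k$-th cluster consists of $N$ eigenvalues $\lambda_k+e_i$, with $|e_i|\le k^{1/8}$.

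They also show that $\|\Pi^\perp\psi\|\le k^{-7/8}$ for every unit vector $\psi$ in the spectral subspace of the cluster. With $u_i=\Pi\psi_{k,i}$, we get
$$\sum_iu_iu_i^*=\Pi+O(k^{-7/4}),\qquad\|(\Pi V\Pi-e_i)u_i\|=O(k^{-3/4}).$$

Let $f$ be the degree two component of $V$, which is almost surely nonzero. By (6.6),
$$\frac1N\sum_ie_i\int f|\psi_{k,i}|^2=\frac1N\operatorname{tr}(\Pi f\Pi V\Pi)+o(1)=\tau_2\|f\|_2^2+o(1).$$
By (6.1) and (6.2), $\tau_2\to\frac1\pi\int_0^\pi p_2\,d\theta=\frac{d-1}{2d}>0$.

On the other hand, almost surely $\|\Pi_\ell V\|_2^2\le C\kappa_\ell N_\ell$ for all $\ell$, with a random constant $C$. Since $s>-1/2$, (6.3) gives
$$\frac1N\sum_ie_i^2=\sum_\ell\tau_\ell\|\Pi_\ell V\|_2^2+o(1)\le C\sum_{\mu\ \rm dyadic}\mu^{-1-2s}+o(1)=O(1).$$
Cauchy–Schwarz completes the proof. ∎

### 6.3. Proof of Theorem 1.4

The eigenvalue $j\hbar$ of $\widehat H_\hbar$ has multiplicity $j$. Its projector satisfies [Th, Lemma 3.2.2]
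$$\Pi_j(x,x)\le C/\hbar. \tag{6.9}$$
Applied with $\hbar/2$ in place of $\hbar$, this gives the variance bound for $V_\hbar$ stated in the introduction.

For $1/2\le N\hbar\le2$, put $\Pi=\Pi_N$ and
$$w=\varepsilon_\hbar\sqrt{\hbar/2\pi},\qquad H_0=(\widehat H_\hbar-N\hbar)/w,\qquad U=\varepsilon_\hbar V_\hbar/w,\qquad\Gamma=\hbar/w\ge c\hbar^{1/2-\alpha}.$$
The $L^2$ covariance of $U$ on $\mathcal V_\hbar$ is $2\pi\hbar$. Products of two functions in the range of $\Pi$ lie in $\mathcal V_\hbar$. Hence, for real symmetric $B$,
$$\mathbb E(\operatorname{tr}BX)^2=2\pi\hbar\int B(x,x)^2dx=\frac\hbar{2\pi}\int_{\mathbb R^2}|\operatorname{tr}(Be^{i\zeta\cdot x})|^2d\zeta .$$

Write $\zeta=r(\cos\theta,\sin\theta)$. Let $P_a^\theta$, for $0\le a<N$, project onto the Hermite state with $a$ quanta along $\zeta$ and $N-1-a$ quanta in the perpendicular direction. With $L_a$ the Laguerre polynomials,
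$$\Pi e^{i\zeta\cdot x}\Pi=\sum_ae^{-\hbar r^2/4}L_a(\hbar r^2/2)\,P_a^\theta .$$
Laguerre orthogonality gives
$$\mathbb E(\operatorname{tr}BX)^2=\frac1{2\pi}\int_0^{2\pi}\sum_a(\operatorname{tr}BP_a^\theta)^2\,d\theta. \tag{6.10}$$
In particular $\mathbb EX^2=I$.

We now diagonalize (6.10). The symmetry group $SU(2)$ acts irreducibly on the range of $\Pi$. The matrices on this space decompose into one component of each spin $\ell=0,\dots,N-1$. The $P_a^\theta$ are the spectral projectors of the spin along an axis that runs over a great circle as $\theta$ varies.

On the component of spin $\ell$, the covariance (6.10) is therefore the average over this circle of the projectors onto zonal vectors. Its nonzero eigenvalues are the Fourier coefficients of the Gram function of these vectors. That function is the Legendre polynomial
$$p_\ell(\phi)=\sum_{j=0}^\ell b_jb_{\ell-j}\,e^{i(\ell-2j)\phi}.$$
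We obtain $N(N+1)/2$ eigenvalues, and they satisfy
$$c/N\le b_jb_{\ell-j}\le C(1+\ell)^{-1/2}. \tag{6.11}$$

We check the hypotheses in turn.

(H1). For a nonnegative finite-rank operator $K$, Bessel's inequality bounds $\mathbb E\,UKU$ by multiplication by $2\pi\hbar K(x,x)$. Take $Z$ as in Lemma 6.1, and let $Q$ be a spectral cutoff at a large power of $N$. Since $D=\Gamma(1+|j-N|)$ on the range of $\Pi_j$, (6.9) gives $\|\mathbb E(QZQ)^2\|\le C\Gamma^{-2}\log N$. The remainder $\Gamma\,\mathbb E\|Z-QZQ\|$ is negligible, and (3.1) applies.

(H2). By (6.11), the $B_a$ with $\sigma_a>N^{-1/20}$ lie in the components of spin $\ell\le CN^{1/5}$. By Schur's lemma, the sum of the squares of a Hermitian orthonormal basis of these components is $O(N^{-3/5})I$.

(H3). By (6.11), $X$ has the law of $\sqrt{T}\,G+X_0$, with a fixed $T>0$ and $X_0$ an independent centred Gaussian. We have $\mathbb EGBG=N^{-1}(\operatorname{tr}B+B^{\mathsf T})$ and $\mathbb EX_0^2=(1-T-T/N)I$. Hence $\|\mathcal K(B)\|\le(1-T)\|B\|$ for traceless $B$.

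(H4). By (6.11), the map $f\mapsto\Pi f\Pi$ on $\mathcal V_\hbar$ has a right inverse $\mathcal L$ with $\|\mathcal L(B)\|_2\le C\|B\|_{\rm HS}$. This gives the covariance condition. By (6.9),
$$\|D^{-1/2}\mathcal L(B)D^{-1/2}\|_{\rm HS}^2\le\operatorname{tr}\big(\mathcal L(B)^2D^{-2}\big)\le\frac{C\|B\|_{\rm HS}^2}{\hbar\Gamma^2}\le C\hbar^{2\alpha-2}\|B\|_{\rm HS}^2 .$$

Proposition 5.1 and the Borel–Cantelli lemma now give GOE statistics.

Finally, as $N\hbar\to1$, any limit of the Wigner distributions of $\Pi/N$ is a $U(2)$-invariant probability measure on the energy sphere. It therefore equals $\mu_L$. Apply Lemma 2.1(2) and Proposition 3.2 to the traceless part of $\Pi\,\mathrm{Op}_\hbar(a)\Pi$, for a countable dense set of symbols and for all the clusters above. As in Theorem 1.1, all quasimodes of width $o(w)$ have semiclassical measure $\mu_L$. ∎

## Appendix A. Construction of the Operator

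The Anderson Hamiltonian on surfaces was constructed in [Mo]. We need a rate of convergence for spectral truncations. We obtain it from the exponential transformation of [HL], which was applied to quadratic forms in [MO].

**Lemma A.1.** *Let $s>-1$ and $c_L=0$, or let $(d,s)=(2,-1)$ and $c_L=\sum_{1\le\ell\le L}N_\ell/\lambda_\ell$. There is $\gamma>0$ with the following property. Almost surely there are constants $C,\Lambda$ and a self-adjoint operator $P$ with compact resolvent such that, for all dyadic $L$, the operator $P_L=-\Delta+V_{\le L}+c_L$ satisfies*
$$P_L+\Lambda\ge1,\qquad \|(P+\Lambda)^{-1}-(P_L+\Lambda)^{-1}\|\le CL^{-\gamma}.$$
*If $d=2$, normalized eigenfunctions with eigenvalue $\lambda\ge1$ satisfy $\|\psi\|_{C^\gamma}\le C\lambda^2$.*

*Proof.* Suppose first that $s>-1$, and choose $\max(0,-s)<a<1$. Gaussian moment bounds, Sobolev embedding and the Borel–Cantelli lemma give $\|V-V_{\le L}\|_{C^{-a}}\le CL^{-\gamma}$.

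Multiplication by an element of $C^{-a}$ maps $H^b$ to $H^{-b}$ for $a<b<1$. For large $\Lambda$, the forms of $P_L+\Lambda$ are therefore uniformly coercive on $H^1$, and they converge in norm at rate $L^{-\gamma}$. This gives the resolvent bound. The eigenvalue equation gives $\|\psi\|_{H^{2-b}}\le C\lambda$, which implies the Hölder bound when $d=2$.

For white noise, let $V_\ell=\Pi_\ell V$ and put
$$Y_L=-\sum_{1\le\ell\le L}V_\ell/\lambda_\ell,\qquad Z_L=|\nabla Y_L|^2-c_L .$$
Note that $c_L=\mathbb E|\nabla Y_L|^2$. As above, $Y_L$ converges to some $Y$ in $C^{3/4}$ at rate $L^{-1/5}$.

For $1\le i\le j$ we have
$$\Pi_n(\nabla V_i\cdot\nabla V_j)=\tfrac12(\lambda_i+\lambda_j-\lambda_n)\,\Pi_n(V_iV_j).$$
This vanishes unless $j-i\le n\le i+j$, and in that range the coefficient is $O(ij)$. Wick's formula gives, for $L'>L$,
$$\mathbb E\|Z_{L'}-Z_L\|_{H^{-1/4}}^2\le C\sum_{j>L}\sum_{1\le i\le j}\frac1{ij}\sum_n\frac{N_n\,a(i,j,n)}{\sqrt{1+n}} .$$
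The inner sum is at most $(1+j-i)^{-1/2}$, so the total is $O(L^{-1/2}\log(2L))$. Hence almost surely $Z_L$ converges to some $Z$ in $H^{-1/4}$, at rate $L^{-1/5}$ along dyadic $L$.

Integration by parts gives
$$\langle e^{Y_L}v,(P_L+\Lambda)e^{Y_L}v\rangle=\int e^{2Y_L}\big(|\nabla v|^2+(V_0+\Lambda-Z_L)|v|^2\big).$$
In dimension two, $H^{3/4}\cdot H^{1/2}\subset H^{1/4}$, and multiplication by $C^{3/4}$ preserves $H^{1/4}$. For large $\Lambda$, the right side therefore defines uniformly coercive operators $Q_L:H^1\to H^{-1}$. They converge in norm to some $Q$ at rate $L^{-1/5}$.

Since $(P_L+\Lambda)^{-1}=e^{Y_L}Q_L^{-1}e^{Y_L}$, the resolvents converge at the same rate to $e^YQ^{-1}e^Y$. This operator is positive, compact and injective, and we define it to be $(P+\Lambda)^{-1}$.

If $\psi=e^Yv$ is a normalized eigenfunction, then $\|v\|_{H^1}\le C\lambda$ and
$$-\operatorname{div}(e^{2Y}\nabla v)=e^{2Y}(Z+\lambda-V_0)v .$$
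The right side is $O(\lambda^2)$ in $H^{-1/2}\subset W^{-1,4}$. Elliptic regularity for continuous coefficients gives $\|v\|_{W^{1,4}}\le C\lambda^2$. Since $W^{1,4}\subset C^{1/2}$, the Hölder bound follows. ∎
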